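\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\sss}{S^2\times S^2}
\newcommand{\cpbar}{\overline{\mathbb{C}P}{}^2}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\Sym}{\mathfrak S_3}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\homeo}{Homeo}
\DeclareMathOperator{\emb}{emb}
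\DeclareMathOperator{\sub}{Sub}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\sw}{SW}
\DeclareMathOperator{\dax}{dax}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Exotic families of embeddings in the $4$-sphere in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed hyperbolic $3$-manifold in $S^4$ whose space of embeddings has infinitely many independent topologically trivial homotopy classes in every positive degree. The same holds with $S^4$ replaced by any smooth $4$-manifold. The families come from a single compact domain in $\R^4$ whose diffeomorphism group has exotic homotopy of infinite rank in all degrees. They are iterated commutators, and we detect them by the holonomy of Seiberg-Witten solutions on closed manifolds containing finite covers of the domain.
\end{abstract}

\maketitle

\section{Introduction}

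The gap between smooth and topological $4$-manifolds found by Donaldson~\cite{donaldson} and Freedman~\cite{freedman} persists in the presence of parameters. A family of embeddings or diffeomorphisms is called \emph{exotic} if it can be contracted topologically but not smoothly. Auckly and Ruberman~\cite{AR1} proved two theorems on exotic embeddings of $3$-manifolds. One takes place in $S^4$, but has no parameters. The other gives spherical families, but only in a finite range of degrees of one parity, and in $4$-manifolds whose second Betti number grows with that range. In this paper we find exotic families in $S^4$, in all degrees at once, and of infinite rank in each degree.

As in~\cite{AR1}, we write $\emb(Y,X)$ and $\emb^{\Top}(Y,X)$ for the spaces of smooth and of locally flat embeddings. We write $\Z^\infty$ for a free abelian group of countably infinite rank.

\begin{theorem}\label{T:A}
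There is a closed connected hyperbolic $3$-manifold $Y$ and a smooth embedding $j\colon Y\to\R^4$ with the following property. Let $X$ be any smooth $4$-manifold, for instance $S^4$, and regard $\R^4$ as a chart in $X$. Then for every $k\geq 1$ the group
\[
\ker\left[\pi_k(\emb(Y,X),j)\to\pi_k(\emb^{\Top}(Y,X),j)\right]
\]
maps onto $\Z^\infty$. In particular, it has a $\Z^\infty$ summand for every $k\geq 2$.
\end{theorem}

\begin{remark}
Since $X$ is arbitrary, these families survive connected sum with any number of copies of $\sss$ outside the chart. They also remain independent as families of unparameterized submanifolds; see Section~\ref{S:sub}.
\end{remark}

We deduce Theorem~\ref{T:A} from a result about diffeomorphisms. For a compact $4$-manifold $M$, set
\[
\cE_k(M)=\ker\left[\pi_k(\diff_\partial(M))\to\pi_k(\homeo_\partial(M))\right].
\]

\begin{theorem}\label{T:B}
There is a compact smooth $4$-dimensional submanifold $M\subset\R^4$ with connected boundary such that $\cE_k(M)$ maps onto $\Z^\infty$ for every $k\geq0$.
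\end{theorem}

The closest earlier result is in the sequel~\cite{AR2} to~\cite{AR1}, which builds on Ruberman's exotic diffeomorphisms~\cite{ruberman:isotopy,ruberman:swpos}. It gives exotic $\Z^\infty$ summands in the homotopy groups of diffeomorphism groups and embedding spaces, again for a bounded range of degrees of one parity and on manifolds that grow with the range. In the $4$-ball, Watanabe's families~\cite{watanabe} and the diffeomorphism of Kang, Park and Taniguchi~\cite{KPT} are exotic, but those constructions detect only finitely many independent classes in each degree. Budney and Gabai~\cite{BG1} found a subgroup of infinite rank in $\pi_0(\diff_\partial(S^1\times D^3))$, but it survives topologically~\cite{BG2}. For related results without parameters, see~\cite{KMT} on exotic hypersurfaces and~\cite{KMPW,konno-mallick} on localizing exotic diffeomorphisms.

There are two obstacles to proving Theorem~\ref{T:B} by gauge theory. A submanifold of $\R^4$ has zero intersection form, and in the recursion of~\cite{AR1,AR2} each new parameter uses a new stabilization. We get around the first with the device that produces small exotic $\R^4$'s: a manifold built with Casson handles inside a complicated $4$-manifold also embeds in the corresponding manifold built with ordinary $2$-handles~\cite{casson,GS}.

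The main new idea addresses the second obstacle. A loop $\beta$ of diffeomorphisms carries a circle $\ell$ around a torus $\beta(\ell)$. If a $\mathrm{spin}^c$ structure pairs non-trivially with this torus, then $\beta$ winds the holonomy along $\ell$. We show that taking the commutator with $\beta$ then raises the degree of an exotic family while keeping it non-trivial (Proposition~\ref{P:comm}). Each new parameter now uses a class in $H_1$ instead of a stabilization, and the finite covers of a fixed manifold can supply arbitrarily many of those.

\medskip\noindent
{\bf Conventions:} Manifolds are smooth and, apart from the ambient manifold $X$ of Theorem~\ref{T:A}, oriented. The subscript $\partial$ indicates maps fixing a neighborhood of the boundary, and the subscript $c$ indicates compact support. Homotopy groups of $\emb^{\Top}$ are defined using locally flat families, so that isotopy extension~\cite{edwards-kirby} applies. On closed $4$-manifolds we identify $H^2$ with $H_2$. A tubular neighborhood is denoted by $\nu$, and the hyperbolic form by $H$.

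\section{Embeddings into \texorpdfstring{$S^4$}{S4}}

Theorem~\ref{T:A} follows from Theorem~\ref{T:B} by a familiar trick: a compactly supported family of diffeomorphisms of $\R^4$ can be translated off its own support.

\begin{proposition}\label{P:emb}
Let $M\subset\R^4\subset X$ be a compact $4$-manifold with connected boundary $Y$, and let $j$ be the inclusion of $Y$. For every $k\geq0$ there is an epimorphism
\[
\ker\left[\pi_{k+1}(\emb(Y,X),j)\to\pi_{k+1}(\emb^{\Top}(Y,X),j)\right]\longrightarrow\cE_k(M).
\]
\end{proposition}

\begin{proof}
Consider the restriction fibration $\emb(M,X)\to\emb(Y,X)$ on the component of the inclusion. An embedding in the fiber over $j$ has image $M$. Otherwise $X$ would be the double of $M$, hence orientable, and the embedding would reverse orientation. The fiber is therefore homotopy equivalent to $\diff_\partial(M)$, and we have a connecting homomorphism
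\[
\partial\colon\pi_{k+1}(\emb(Y,X),j)\to\pi_k(\diff_\partial(M)).
\]
The same holds topologically, so $\partial$ takes the kernel in the statement into $\cE_k(M)$.

Let $a\colon S^k\to\diff_\partial(M)$ represent an element of $\cE_k(M)$, and extend each $a(v)$ by the identity. Choose translations $\tau_s$ of $\R^4$ with $\tau_0=1$ and $\tau_1(M)\cap M=\emptyset$, and put
\[
J(s,v)=\tau_s\,a(v)\,\tau_s^{-1}\circ j .
\]
This equals $j$ if $s\in\{0,1\}$ or if $v$ is the base point, so it defines a class in $\pi_{k+1}(\emb(Y,X),j)$. The same formula gives a family of embeddings of $M$ running from $a(v)$ to the inclusion. Hence $\partial[J]=[a]$ when the suspension is suitably oriented. Substituting a topological contraction of $a$ into the formula gives a topological contraction of $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}, assuming Theorem~\ref{T:B}]
Let $M^+\subset\R^4$ be $M$ together with an external collar. By~\cite[Theorem 2.6]{ruberman:seifert}, every closed oriented $3$-manifold admits an invertible homology cobordism to a hyperbolic one. So the collar contains a connected hyperbolic $3$-manifold $Y$ that separates its ends, and $Y$ bounds a manifold $M'$ with $M\subset M'\subset M^+$. Extension by the identity gives homomorphisms $\cE_k(M)\to\cE_k(M')\to\cE_k(M^+)$ whose composition is an isomorphism. Thus $\cE_k(M')$ maps onto $\Z^\infty$ for all $k\geq 0$. Apply Proposition~\ref{P:emb} to $M'$.
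\end{proof}

\section{Surgery and Casson handles}\label{S:tools}

This section collects the topological constructions needed for Theorem~\ref{T:B}.

\subsection{Dragging a surgery circle}
The following construction goes back to Wall~\cite{wall}; the barbell maps of~\cite{BG1} are closely related. Let $\Sigma\subset N^4$ be an embedded sphere with a fixed neighborhood $\nu(\Sigma)=S^2\times D^2$. Surgery replaces this with $D^3\times S^1$, giving a manifold $N_\Sigma$ containing a framed circle $\gamma$.

Take a family of framed circles in $N_\Sigma$, based at $\gamma$ and parameterized by $S^{i+1}=D^{i+1}/S^i$. It extends to diffeomorphisms $\Phi_w\in\diff_c(N_\Sigma)$, $w\in D^{i+1}$, equal to the identity at a base point of $S^i$. For $w\in S^i$ the map $\Phi_w$ fixes $D^3\times S^1$, so it defines a diffeomorphism of $N$ that is \emph{the identity on $\nu(\Sigma)$}. We call the resulting family a \emph{drag along $\Sigma$}. This gives a homomorphism from $\pi_{i+1}$ of the space of framed circles to $\pi_i(\diff_c(N))$. We say that the circles \emph{sweep out} the image of $[S^{i+1}\times S^1]$ in $H_{i+2}(N_\Sigma)$.

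If $\beta$ is a loop of diffeomorphisms and $\ell$ is a loop in the manifold, let $\beta(\ell)$ be the homology class of the torus $(t,s)\mapsto\beta(t)(\ell(s))$.

\begin{lemma}\label{L:drag}
{\bf (a)} Suppose $x\in H_2(N)$ is represented by a map $S^2\to N\setminus\Sigma$ and $x\cdot x=0$. Then there is a drag along $\Sigma$, from a loop of circles sweeping out $\pm x$, which acts on the second homology of any $4$-manifold containing $N$ by
\begin{equation}\label{E:wall}
z\mapsto z+(z\cdot x)[\Sigma]-(z\cdot\Sigma)\,x .
\end{equation}
{\bf (b)} Let $\beta$ be a loop of diffeomorphisms of a closed manifold, obtained by dragging simultaneously along disjoint spheres $\Sigma_n$. Suppose the $n^{th}$ circle sweeps out the $3$-dimensional class $h_n$. Then for any loop $\ell$ that misses the $\nu(\Sigma_n)$,
\[
\beta(\ell)=\sum_n\pm(\ell\cdot h_n)[\Sigma_n].
\]
\end{lemma}

\begin{proof}
For (a), pull a small arc of $\gamma$ across the given map of $S^2$. By general position this is a loop of embedded circles, and the framing closes up because $x\cdot x$ is even. Formula~\eqref{E:wall}, for one of the two directions of the loop, is Wall's calculation~\cite{wall}.

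For (b), the torus bounds the $3$-chain $(w,s)\mapsto\Phi_w(\ell(s))$ in the surgered manifold. Up to sign, the intersection number of this chain with $\gamma_n$ is that of $\ell$ with the cycle swept out by $\Phi_w^{-1}(\gamma_n)$. Pointwise inversion negates relative homotopy classes in a pair of topological groups, so this cycle represents $-h_n$. Removing the copies of $D^3\times S^1$ from the chain gives a homology from the torus to $\pm\ell\cdot h_n$ copies of $\partial D^3\times\mathrm{pt}$ for each $n$. These spheres are parallel to $\Sigma_n$.
\end{proof}

We need two consequences of the work of Dax~\cite{dax} on families of circles and arcs.
\begin{enumerate}
\item[(D1)] If $N^4$ is simply connected, the class swept out by a loop of circles gives an isomorphism $\pi_1(\emb(S^1,N))\cong H_2(N)$ \cite{kosanovic}.
\item[(D2)] Let $N^4$ be compact with non-empty boundary, and let $\pi=\pi_1(N)$. Let $\emb_\partial(I,N)$ be the space of neat arcs with fixed ends, based at a boundary-parallel arc. There is an exact sequence
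\[
\pi_2(\emb_\partial(I,N))\longrightarrow\pi_3(N)\xrightarrow{\ \dax\ }\Z[\pi\setminus1],
\]
natural for inclusions, in which the first map takes the class swept out. The values of $\dax$ are invariant under $g\mapsto g^{-1}$. On Whitehead products,
\[
\dax[y_1,y_2]=\bar\lambda(y_1,y_2)+\bar\lambda(y_2,y_1),
\]
where $\bar\lambda$ is the equivariant intersection form with the coefficient of $1$ removed~\cite[\S1.1 and \S3]{KT}.
\end{enumerate}

\subsection{Casson replacements}
A Casson handle is an increasing union of finite towers, each built on the attaching region with $1$- and $2$-handles. We use the following standard facts; see~\cite{casson,freedman} and~\cite[Chapter 9]{GS}. All maps here preserve the framed attaching circle.
\begin{enumerate}
\item[(C1)] A Casson handle is homeomorphic to an open $2$-handle.
\item[(C2)] A Casson handle embeds smoothly in the standard $2$-handle. Given finitely many Casson handles, there is one that embeds smoothly in each of them.
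\item[(C3)] Let $V$ be simply connected, and let a framed link in $\partial V$ bound immersed disks $D_i$ with $D_i\cdot D_j=0$ for all $i,j$, where the framing is used when $i=j$. Suppose there are classes $v_i\in H_2(V)$ of even square with $v_i\cdot D_j=\delta_{ij}$. Then $V$ contains disjoint Casson handles attached along the link.
\end{enumerate}

\begin{lemma}\label{L:casson}
Let $V$ be compact and simply connected, and suppose that $H_2(V)$ contains a sublattice $sH\oplus\langle-1\rangle$. Then every framed link in $\partial V$ with at most $s$ components is the attaching link of disjoint Casson handles in $V$.
\end{lemma}

\begin{proof}
Let $u_i,v_i,e$ be a standard basis of the sublattice, and choose immersed disks $D_i$ bounded by the link. Every class in $H_2(V)$ is spherical, and so may be added to a disk. Since the sublattice is unimodular, we can first make the $D_i$ orthogonal to it. Adding $e$ where necessary, we make each $D_i\cdot D_i$ even. Put $a_{ij}=D_i\cdot D_j$ and replace $D_i$ by
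\[
D_i+u_i-\tfrac12a_{ii}v_i-\sum_{j>i}a_{ij}v_j .
\]
These disks and the classes $v_i$ satisfy the hypotheses of (C3).
\end{proof}

\begin{definition}
Let $N$ be a compact $4$-manifold and $\cL\subset\partial N$ a framed link. Write $N(\cL)$ for the result of attaching $2$-handles along $\cL$. A \emph{Casson replacement} of $N(\cL)$ is the interior of a manifold obtained by attaching Casson handles instead. A \emph{truncation} of it is the union of $N$ with finitely many stages of these Casson handles.
\end{definition}

By (C1) and (C2), a Casson replacement is homeomorphic to $\Int N(\cL)$ by a map fixing $\Int N$, and is diffeomorphic to an open subset of $N(\cL)$. Each of its compact subsets lies in the interior of a truncation. We regard a truncation as a submanifold of the replacement by pushing its boundary slightly inward. If $\partial N$ is connected, so is the boundary of each truncation.

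\subsection{Higher parameter families}
Let $a\colon S^{i-1}\to\diff_\partial(N)$ and $\beta\colon S^1\to\diff_\partial(N)$ be based at the identity. (For $i=1$, $a$ is a single diffeomorphism.) The commutator
\begin{equation}\label{E:samelson}
\langle a,\beta\rangle(t,v)=a(v)^{-1}\beta(t)\,a(v)\,\beta(t)^{-1}
\end{equation}
is the identity on $S^1\vee S^{i-1}$. It therefore defines a class in $\pi_i(\diff_\partial(N))$, the Samelson product. A topological contraction of $a$ gives one of $\langle a,\beta\rangle$, whatever $\beta$ is. Thus
\begin{equation}\label{E:ideal}
a\in\cE_{i-1}(N)\quad\Longrightarrow\quad\langle a,\beta\rangle\in\cE_i(N).
\end{equation}

\section{Families and invariants}\label{S:inv}

We use parameterized Seiberg-Witten theory as in~\cite{ruberman:swpos,li-liu,AR2}. Let $Z$ be a closed $4$-manifold with $H_1(Z)$ torsion-free, so that a $\mathrm{spin}^c$ structure is determined by its first Chern class $c$. Fix a homology orientation. We only consider classes $c$ whose moduli space has formal dimension $-1$; this fixes $c\cdot c$.

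Let $\cP$ be the contractible space of pairs consisting of a metric and a self-dual perturbation. Let $\cP_c^\emptyset$ be the open subset on which the equations for $c$ have no solution, reducible or not. An orientation-preserving diffeomorphism $f$ acts on $\cP$ by push-forward, and takes $\cP_c^\emptyset$ to $\cP_{f(c)}^\emptyset$. We start with a version of the neck-stretching argument of Kronheimer and Mrowka~\cite{KM}.

\begin{lemma}\label{L:vanish}
Let $\Sigma\subset Z$ be a sphere with $\nu(\Sigma)=S^2\times D^2$, and let $\mathcal F$ be a compact set of diffeomorphisms that are the identity on $\nu(\Sigma)$. There is a metric $g$ such that
\[
\bigl((1-s)g+sf_*g,\ 0\bigr)\in\cP_c^\emptyset
\]
for all $s\in[0,1]$, all $f\in\mathcal F$, and all $c$ of formal dimension $-1$ with $c\cdot\Sigma\neq0$.
\end{lemma}

\begin{proof}
Choose a metric that is the standard product on a collar $I\times S^1\times S^2\subset\nu(\Sigma)$, and let $g_L$ be obtained by stretching the collar to length $L$. The metrics $(1-s)g_L+sf_*g_L$ equal $g_L$ on the collar, where the scalar curvature is positive. Elsewhere they range over a compact set independent of $L$.

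Let $F$ be the curvature of the determinant connection of a solution. The Weitzenb\"ock formula bounds $\|F^+\|_{L^2}$ in terms of the $L^2$ norm of the negative part of the scalar curvature. Since $\|F\|^2=2\|F^+\|^2-4\pi^2\,c\cdot c$, we get a bound on $\|F\|^2$ independent of $L$, $s$, $f$ and $c$. But the integral of $F$ over each $2$-sphere in the collar has absolute value at least $2\pi$, so $\|F\|^2$ is at least a fixed positive multiple of $L$. Take $g=g_L$ with $L$ large.
\end{proof}

\subsection{Holonomy invariants}
Fix loops $\ell_1,\dots,\ell_k$ in $Z$, and assume that $b^+(Z)>k+2$. The holonomy of the determinant connection around $\ell_j$ is a circle-valued function on gauge equivalence classes of configurations. Let $\theta_j$ be the corresponding one-dimensional cohomology class. It depends only on the homology class of $\ell_j$.

Let $i\leq k$, let $\Xi$ be an oriented $i$-manifold bounding a compact oriented manifold $\Xi'$, and let $z\colon\Xi\to\cP_c^\emptyset$ be a map. Extend $z$ generically to $\Xi'\to\cP$. The parameterized moduli space $\cM$ has no reducibles and is a closed oriented $i$-manifold. Put
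\[
I_c(z)=\langle\theta_1\cup\dots\cup\theta_i,[\cM]\rangle\in\Z .
\]
Two choices of $\Xi'$ and extension form a closed family in $\cP$. This is homotopic to a constant family in $\cP_c^\emptyset$, and a generic homotopy has no reducibles because $i+2<b^+(Z)$. So $I_c(z)$ is well defined. It is additive, and depends only on the oriented bordism class of $z$ in $\cP_c^\emptyset$.

\begin{definition}
Fix $p\in\cP_c^\emptyset$. For a based family $a\colon S^i\to\diff(Z)$, set $\sw(a,c)=I_c(a\cdot p)$. When $i=0$ we require the diffeomorphism $a$ to act trivially on homology.
\end{definition}

This is a homomorphism on $\pi_i(\diff(Z))$ for $i\geq1$, and on the group of homologically trivial mapping classes for $i=0$. In the latter case it is Ruberman's count of solutions along a path from $p$ to $a\cdot p$, and does not depend on $p$. A compact family of parameters admits solutions for only finitely many classes of formal dimension $-1$. So for fixed $p$ and $a$, only finitely many of the numbers $\sw(a,c)$ are non-zero.

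\begin{proposition}\label{P:comm}
Let $1\leq i\leq k$, let $a\colon S^{i-1}\to\diff(Z)$ be as in the definition, and let $\beta$ be a loop in $\diff(Z)$ based at the identity. Suppose that
\begin{enumerate}
\item the loop $\beta(t)^{-1}\cdot p$ is null-homotopic in $\cP_c^\emptyset$, and
\item $c\cdot\beta(\ell_j)=0$ for $j<i$.
\end{enumerate}
Then
\[
\sw(\langle a,\beta\rangle,c)=\pm\bigl(c\cdot\beta(\ell_i)\bigr)\,\sw(a,c).
\]
\end{proposition}

\begin{proof}
Define $F\colon S^1\times S^{i-1}\to\diff(Z)$ by
\[
F(t,v)=\beta(t)\,a(v)\,\beta(t)^{-1}=a(v)\,\langle a,\beta\rangle(t,v).
\]
We claim that $I_c(F\cdot p)=\pm\sw(\langle a,\beta\rangle,c)$. For $i\geq2$, homotope $a$ to be the identity near the base point, and homotope $\langle a,\beta\rangle$ to be the identity outside a small cell on which $a(v)=1$. This shows that $F$ is bordant, in the identity component of $\diff(Z)$, to the disjoint union of the sphere $\langle a,\beta\rangle$ and the map $(t,v)\mapsto a(v)$. The latter extends over $D^2\times S^{i-1}$, and so contributes nothing. For $i=1$, the map $F$ consists of a constant loop and the translate of $\langle a,\beta\rangle$ by $a$. This translation preserves $c$, $\theta_1$ and the homology orientation. This proves the claim.

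By (1), the family $F\cdot p$ is homotopic in $\cP_c^\emptyset$ to $(t,v)\mapsto\beta(t)a(v)\cdot p$. Let $z\colon D^i\to\cP$ be a generic extension of $a\cdot p$, with moduli space $\cM$ of dimension $i-1$. Then $(t,w)\mapsto\beta(t)\cdot z(w)$ extends our family over $S^1\times D^i$. The extension is regular, and its moduli space is $S^1\times\cM$, where $(t,m)$ corresponds to the push-forward of the solution $m$ by $\beta(t)$.

The holonomy of that solution around $\ell_j$ is the holonomy of $m$ around $\beta(t)^{-1}\circ\ell_j$. As $t$ goes around the circle, it winds $\pm c\cdot\beta(\ell_j)$ times. So on $S^1\times\cM$ the class $\theta_j$ becomes $\theta_j|_{\cM}\pm(c\cdot\beta(\ell_j))\,dt$. By (2), the product of the first $i$ of these classes evaluates to $\pm(c\cdot\beta(\ell_i))\langle\theta_1\cup\dots\cup\theta_{i-1},[\cM]\rangle$.
\end{proof}

\subsection{A count modulo two}
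To start the induction we will write a diffeomorphism as a product of factors that act non-trivially on homology. Following the approach of~\cite{ruberman:swpos,AR2}, we keep track of several $\mathrm{spin}^c$ structures at once and count modulo two.

Let $\cK$ be a set of classes of formal dimension $-1$, and suppose $p\in\cP_c^\emptyset$ for all $c\in\cK$. For an orientation-preserving diffeomorphism $f$ that permutes $\cK$, let $\xi(f)\in\Z_2[\cK]$ be the finite sum in which the coefficient of $c$ counts the solutions along a generic path from $p$ to $f\cdot p$. It depends only on the isotopy class of $f$, and concatenation of paths gives
\begin{equation}\label{E:cocycle}
\xi(f_1f_2)=\xi(f_1)+f_1\cdot\xi(f_2).
\end{equation}
If $f$ acts trivially on homology, the coefficients of $\xi(f)$ are the $\sw(f,c)$ reduced modulo $2$.

We use the following case of the gluing formula of Baraglia and Konno. It makes no assumption on $b_1$.

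\begin{theorem}[{\cite[Theorem 1.1]{BK}}]\label{T:BK}
Suppose $Z=Z'\cs\sss$ with $b^+(Z)>2$, and let $K\in\cK$ come from a class of formal dimension $0$ on $Z'$. Let $r$ be a diffeomorphism supported in the $\sss$ summand that acts as $-1$ on the second homology of that summand. Then the coefficient of $K$ in $\xi(r)$ is $\sw(Z',K)$ modulo $2$.
\end{theorem}

\section{Specific choices}\label{S:blocks}

We construct two open subsets $A$ and $B$ of $\R^4$. The first carries an exotic diffeomorphism, and the second supplies the $3$-cycles needed in Lemma~\ref{L:drag}(b). We then place $A$, and any number of copies of the universal cover of $B$, in the stabilization of a symplectic manifold.

\subsection{The manifold \texorpdfstring{$A$}{A}}
The $K3$ surface contains three disjoint nuclei $N^{(1)},N^{(2)},N^{(3)}$~\cite{gompf-mrowka}, and has a symplectic form for which their fibers $T^{(i)}$ are symplectic~\cite{gompf}, \cite[Lemma 2.1]{chen-kwasik}. Blow up a point of $N^{(3)}$, and set $R_0=N^{(3)}\cs\cpbar$. Let $u,v$ be a hyperbolic basis of $H_2(N^{(3)})$, let $e$ be the exceptional class, and put $x=2e+u+2v$. With $K$ the canonical class,
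\begin{equation}\label{E:x}
x\cdot x=0,\qquad x\cdot v=1,\qquad K\cdot x=-2 .
\end{equation}
Let $R=R_0\cs\sss$, and let $S$ and $S^*$ be the two factor spheres.

\begin{lemma}\label{L:sigma}
The class $x$ is represented by an embedded sphere $\sigma\subset R$ that meets $S$ transversely in a non-empty set, with $R\setminus(S\cup\sigma)$ simply connected.
\end{lemma}

\begin{proof}
By~\eqref{E:wall}, a drag along $S^*$ using the class $-x$ takes $[S]$ to $[S]+x$. A drag along $S$ using $-v$ takes this to $x$. Let $\sigma$ be the image of $S$ under the composition, made transverse to $S$.

Both $R\setminus S$ and $R\setminus\sigma$ are simply connected. So the finitely generated group $\pi_1(R\setminus(S\cup\sigma))$ is generated by finitely many meridians of $S$, and also by finitely many meridians of $\sigma$. A finger move of $\sigma$ through $S$ imposes the relation that a chosen meridian of $S$ commutes with a chosen meridian of $\sigma$~\cite{casson}. After finitely many such moves (at least one), the group is abelian. It is then trivial, because $[S^*]$ and $v$ are algebraically dual to $[S]$ and $x$.
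\end{proof}

Let $P$ be a regular neighborhood of $S\cup\sigma$. It is a plumbing of two trivial disk bundles at $n$ positive and $n$ negative points, for some $n\geq1$. Its standard diagram~\cite[\S6.1]{GS} has two $0$-framed unknots joined by $2n$ parallel clasps of alternating signs, with a dotted circle at each clasp but one. Let $\cL_A$ consist of $0$-framed meridians of the dotted circles. Cancelling the $1$-handles leaves a $0$-framed unlink, so
\[
Q:=P(\cL_A)\cong(S^2\times D^2)\,\natural\,(S^2\times D^2)\subset\R^4 .
\]
Each of $S$ and $\sigma$, taken by itself, is isotopic in $Q$ to the core of a summand. Hence $Q\setminus S$ contains a sphere in the class $x$, and $Q\setminus\sigma$ contains a sphere in the class $[S]$.

Next we make room for Casson handles. Choose $q$ with $2q-2\geq\max(4,2n-1)$. Let $U$ be the symplectic sum~\cite{gompf} of the blown-up $K3$ surface and $E(q)\cs\cpbar$, along $T^{(1)}$ and a fiber in a nucleus of $E(q)$. Let $T$ be a second fiber in that nucleus, let $T'=T^{(2)}$, and put
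\[
U^\circ=U\setminus\Int(\nu(T)\cup\nu(T')),\qquad W=U^\circ\cs\sss\supset R .
\]
The manifold $U^\circ$ is simply connected. Indeed, the sections of the nuclei kill the meridians of $T^{(1)}$ and $T^{(2)}$, and the section of $E(q)$ then kills the meridian of $T$. The complement of the nucleus in $E(q)\cs\cpbar$ lies in $U^\circ\setminus R_0$ and carries a sublattice $(2q-2)H\oplus\langle-1\rangle$.

By Lemma~\ref{L:sigma}, $W\setminus\Int P$ is simply connected. Lemma~\ref{L:casson} now gives a Casson replacement $A$ of $Q$ with
\[
S\cup\sigma\subset A\subset W .
\]
It embeds smoothly in $\R^4$. It is also homeomorphic to $\Int Q$ by a map fixing $S\cup\sigma$, so Lemma~\ref{L:drag}(a) applies to both spheres inside $A$. We obtain a drag $d\in\diff_c(A)$ along $S$ and a drag $d'\in\diff_c(A)$ along $\sigma$, with
\begin{equation}\label{E:d}
d_*(z)=z+(z\cdot x)[S]-(z\cdot S)\,x,\qquad d'_*=d_*^{-1}.
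\end{equation}

We need one more diffeomorphism, which is not supported in $A$. Take a product of two reflections of $S^2$ that preserves $\nu(S)=S^2\times D^2$. Near a fixed point away from $\nu(S)$ it is a rotation by $\pi$. Untwist it there, so that it fixes the ball used for the connected sum, and extend it by the identity to $r\in\diff_\partial(W)$. Then $r^2$ is the Dehn twist on the connected sum neck. Rotating one factor of $\sss$ undoes this twist, so $r^2$ is isotopic to the identity.

\begin{lemma}\label{L:alpha}
There is a diffeomorphism $\alpha\in\diff_c(A)$ such that
\begin{enumerate}
\item $\alpha$ is isotopic in $\diff_\partial(W)$ to $(drd^{-1})\,r^{-1}\,(d')^2$, and
\item $\alpha$ is isotopic to the identity through homeomorphisms supported in a compact subset of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surgered manifold $W_S\cong U^\circ$ is simply connected. The map $r$ induces a diffeomorphism $\bar r$ of $W_S$ that acts trivially on $H_2$, preserves $D^3\times S^1$, and reverses its core. Suppose $d$ is the drag coming from a loop of embeddings $e_t\colon D^3\times S^1\to A_S$. Then $rdr^{-1}$ comes from the loop $\bar re_t\bar r^{-1}$, which sweeps out the opposite class. So $drd^{-1}r^{-1}$ comes from a loop that sweeps out twice the class of $e_t$.

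By (D1), the underlying loop of unframed circles is homotopic in $W_S$ to the square of the loop given by $e_t$. Carrying the framings along this homotopy, we arrive at a loop of framed circles in $A_S$. Hence $drd^{-1}r^{-1}$ is isotopic to some $\delta\in\diff_c(A)$. Put $\alpha=\delta\,(d')^2$. This gives (1). By~\eqref{E:d} we have $\delta_*=d_*^2$, so $\alpha$ acts trivially on $H_2(W)$.

Choose a compact topological copy $Q'\subset A$ of $Q$, the complement of a collar, whose interior contains the support of $\alpha$. The \emph{variation} of $\alpha$ is the homomorphism $H_2(Q',\partial Q')\to H_2(Q')$ that sends a relative cycle $z$ to $z-\alpha(z)$. The composition
\[
H_2(W)\to H_2(Q',\partial Q')\to H_2(Q')\to H_2(W)
\]
is $1-\alpha_*=0$. The basis $[S],x$ of $H_2(Q')$ has algebraic duals in $W$, so the first map is onto and the last is injective. Thus the variation vanishes.

By Orson and Powell~\cite[Theorem A]{orson-powell} (see also~\cite{GGHKP}), a boundary-fixing homeomorphism of a compact simply connected $4$-manifold with connected boundary is topologically isotopic to the identity, relative to the boundary, if its variation vanishes. This gives (2).
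\end{proof}

\subsection{The manifold \texorpdfstring{$B$}{B}}
Let $E$ be the exterior of the trefoil, with meridian $\mu$. View it as the exterior of a knotted arc in $D^3$, so that
\[
S^1\times E\subset(S^1\times D^3)\cup(D^2\times S^2)=S^4 .
\]
The curves $S^1\times\mathrm{pt}$ and $\mu$ in the boundary of $S^1\times E$ are the attaching circles of disjoint $2$-handles in the complement. The $(2,1)$-cable of $\mu$ is unknotted in the boundary of the second handle, so it bounds a smooth disk in that handle. Let $\cL_B$ consist of $S^1\times\mathrm{pt}$ and this cable, framed by their disks. Then
\[
B_0:=(S^1\times E)(\cL_B)\subset\R^4,\qquad\pi_1(B_0)=\pi_1(E)/\langle\!\langle\mu^2\rangle\!\rangle=\Sym,
\]
the symmetric group on three letters.

The trefoil is the link of the discriminant in $\mathbb C^2/\Sym$. So the $\Sym$-cover of $E$ is the exterior of the three-component Hopf link, which is $S^1\times\Pi$ for a pair of pants $\Pi$. The universal cover of $B_0$ is therefore $T^2\times\Pi$ with twelve $2$-handles attached, four along each boundary component.

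Form the symplectic sum of $T^2\times S^2$, along three fibers, with three copies of $(U,T)$. Remove the three copies of $\Int\nu(T')$ and call the result $G$. Thus
\[
G=(T^2\times\Pi)\cup U^\circ\cup U^\circ\cup U^\circ .
\]
We call the copies of $U^\circ$ the \emph{legs} of $G$, and we orient $B_0$ compatibly with $T^2\times\Pi\subset G$.

\begin{lemma}\label{L:B}
There is a Casson replacement $B$ of $B_0$ such that
\begin{enumerate}
\item the inclusion of the interior of $T^2\times\Pi$ extends to a smooth embedding of the universal cover $\wt B$ in $G$, and
\item some truncation $B'$ carries a family of arcs $S^2\to\emb_\partial(I,B')$ whose lifts to $\wt B$ sweep out non-zero classes in $H_3(\wt B)=H_3(T^2\times\Pi)\cong\Z^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:casson}, each leg contains disjoint Casson handles attached along the four lifted components of $\cL_B$ in its boundary. Use (C2) to find one Casson handle that embeds in all twelve, and attach it along both components of $\cL_B$. This gives (1).

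For (2), we first compute part of the equivariant intersection form $\lambda$, which is the same for $B$ as for $B_0$. The cable of $\mu$ bounds a M\"obius band with core $\mu$. Together with the core of its $2$-handle, this gives a projective plane in $B_0\subset S^4$, whose normal Euler number is $\pm2$ by~\cite{massey}. Its preimage in the universal cover consists of three disjoint spheres of square $\pm4$. On one of them $\mu$ acts as the antipodal map. Its class $y\in\pi_2(B)$ satisfies
\[
\lambda(y,y)=\pm4(1-\mu).
\]

The homotopy groups of $B$ are the direct limits of those of its truncations, so (D2) defines $\dax$ on $\pi_3(B)$. For $g\in\Sym$ and a $3$-cycle $\rho$, it gives
\[
\dax[gy,gy]=\mp8\,g\mu g^{-1},\qquad\dax[\rho y,y]=\pm4(\rho+\rho^{-1}-2\rho\mu).
\]
The inversion-invariant elements of $\Z[\Sym\setminus1]$ are generated by the three transpositions and $\rho+\rho^{-1}$. So the values of $\dax$ on Whitehead products generate a subgroup of finite index in them.

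Since $\wt B$ is simply connected, the Hurewicz map $\pi_3(B)\to H_3(\wt B)$ is onto. It kills Whitehead products. Take a class with non-zero Hurewicz image, pass to a multiple, and subtract Whitehead products to obtain a class $h$ with non-zero Hurewicz image and $\dax(h)=0$. It comes from a class with vanishing Dax invariant in some truncation $B'$, and exactness in (D2) gives the family. Its lifts sweep out the translates of $h$ by the deck group.
\end{proof}

\subsection{The closed manifolds}
For $m\geq1$, take another copy of $T^2\times S^2$, which we call the \emph{hub}, and remove neighborhoods of $3m+1$ fibers. Glue in one copy of $U\setminus\Int\nu(T')$ and $m$ copies $G_1,\dots,G_m$ of $G$. The result $X_m$ is a symplectic sum, so it is symplectic by~\cite[Theorem 1.4]{gompf}. Its canonical class $K$ still satisfies~\eqref{E:x} on the first copy of $U$, and $\sw(X_m,K)=\pm1$ by Taubes~\cite{taubes}.

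The product pieces have fundamental groups generated by their boundary tori, and each of these tori is glued to a simply connected piece. So $\pi_1(X_m)$ is free of rank $2m$. Also $b^+(X_m)\geq4(3m+1)$. Stabilize in the first copy of $U$ to get
\[
A\subset W\subset Z_m:=X_m\cs\sss,\qquad\text{and let}\qquad\cK=\{c_n=K+2n[S]\mid n\in\Z\}.
\]
Every $c_n$ has formal dimension $-1$ and satisfies $c_n\cdot\sigma=-2$.

\begin{proposition}\label{P:base}
Let $\alpha_i=d^i\alpha d^{-i}$ for $i\in\Z$. For every $m$, the vectors $(\sw(\alpha_i,c))_{c\in\cK}$, computed in $Z_m$, are linearly independent modulo $2$.
\end{proposition}

\begin{proof}
The drag $d'$ is the identity on $\nu(\sigma)$. By Lemma~\ref{L:vanish} we can choose $p$ so that $\xi$ is defined and $\xi(d')=0$. Write $r'=drd^{-1}$. By~\eqref{E:x} and~\eqref{E:d},
\[
d(c_n)=c_{n-1},\qquad d'(c_n)=c_{n+1},\qquad r(c_n)=c_{-n},\qquad r'(c_n)=c_{-n-2}.
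\]
Let $\epsilon(f)\in\Z_2$ be the sum of the coefficients in $\xi(f)$ of the $c_n$ with $n$ even. By~\eqref{E:cocycle}, $\epsilon$ is a homomorphism on the group of diffeomorphisms that permute $\cK$ and preserve the parity of $n$. This group contains $r$, $r'$ and $(d')^2$, and $\epsilon((d')^2)=0$.

The squares of $r$ and $r'$ are isotopic to the identity. So by~\eqref{E:cocycle}, $\xi(r)$ is invariant under $r$ and $\xi(r')$ is invariant under $r'$. The involution $r'$ acts freely on the even indices, which gives $\epsilon(r')=0$. The involution $r$ fixes only $c_0=K$, so $\epsilon(r)$ is the coefficient of $K$ in $\xi(r)$. That is $1$ by Theorem~\ref{T:BK}.

Lemma~\ref{L:alpha}(1) now gives $\epsilon(\alpha)=1$, and in particular $\xi(\alpha)\neq0$. Since $\alpha$ acts trivially on homology, \eqref{E:cocycle} shows that $\xi(\alpha_i)=d^i\cdot\xi(\alpha)$. These are the translates of a non-zero finitely supported function on $\Z$, so they are linearly independent.
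\end{proof}

\section{Proof of Theorem~\ref{T:B}}

Choose a truncation $A'$ of $A$ whose interior contains $\nu(\sigma)$ and the supports of $d$, of $\alpha$, and of the isotopy in Lemma~\ref{L:alpha}(2). With $B'$ as in Lemma~\ref{L:B}, define
\[
M=A'\,\natural\,B'\,\natural\,(S^1\times D^3).
\]
We attach $B'$ along a $3$-ball containing the endpoints of its family of arcs, and we regard the last summand as a $1$-handle with both feet on $A'$. Each summand embeds in $\R^4$ and has connected boundary, so the same is true of $M$. None of these choices depends on $k$.

\subsection*{The families}
Let $\gamma\subset M_\sigma$ be the circle created by surgery on $\sigma$. For $j\geq1$, push a finger of $\gamma$ over the $1$-handle $j$ times and then into $B'$, so that it meets $B'$ in the base arc. Move this arc through the family of Lemma~\ref{L:B}(2). The normal framing extends over the family because $\pi_2(SO(3))=0$. Moving the base point back along the finger, we get a $2$-sphere of framed circles based at $\gamma$. Let $\beta_j$ be the resulting drag along $\sigma$, a loop in $\diff_\partial(M)$.

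For $k\geq0$ and $i\in\Z$, put
\[
a_{k,i}=\langle\cdots\langle\langle\alpha_i,\beta_1\rangle,\beta_2\rangle\cdots,\beta_k\rangle\in\pi_k(\diff_\partial(M)).
\]
By Lemma~\ref{L:alpha}(2) and~\eqref{E:ideal}, these classes lie in $\cE_k(M)$.

\subsection*{The cover}
Now fix $k$, and let $m=k+1$. Define a homomorphism $\pi_1(M)\to\Sym\times\Z_m$ as follows. It is trivial on $\pi_1(A')$, it is the surjection $\pi_1(B')\to\pi_1(B)=\Sym$ on the second factor, and it sends the loop over the $1$-handle to a generator of $\Z_m$. The corresponding cover $\wt M$ consists of $6m$ copies of $A'$ and $m$ copies of the preimage $\wt B'\subset\wt B$ of $B'$, joined by $1$-handles.

Choose one copy $A'_0$ of $A'$, containing the lift $\sigma_0$ of $\sigma$. The lifts of the fingers for $\beta_1,\dots,\beta_k$ that start in $A'_0$ end in distinct copies of $\wt B'$. Number the copies so that the $j^{th}$ finger ends in $\wt B'_j$.

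We embed $\wt M$ in $Z_m$, preserving orientation. Send $A'_0$ to $A'\subset W$, and send $\wt B'_j$ into $G_j$ by Lemma~\ref{L:B}(1). Send the other copies of $A'$ into disjoint small balls in the hub, which is possible because $A'$ embeds in $\R^4$.

The complement of these pieces is connected. Indeed, the complement of $P$ and the $m$ copies of $T^2\times\Pi$ is connected, since every leg meets the hub. Removing $1$- and $2$-handles, or pieces with connected boundary, does not disconnect it. So we can embed the $1$-handles of $\wt M$ along disjoint arcs in the complement.

An element of $\cE_k(M)$ has a unique lift to $\wt M$ that fixes the whole boundary. For $k\geq1$ this holds because the family lies in the identity component and $\partial M$ is fixed. For $k=0$ it holds because the diffeomorphism is homotopic to the identity relative to $\partial M$, and then so is its lift. Extending by the identity gives a homomorphism
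\[
\cE_k(M)\to\pi_k(\diff(Z_m)),\qquad a\mapsto\wt a,
\]
whose values for $k=0$ act trivially on homology. The loops $\beta_j$ lift in the same way, and lifting commutes with the product~\eqref{E:samelson}.

\subsection*{The computation}
The loop $\wt\beta_j$ is a simultaneous drag along all the lifts of $\sigma$. The circle belonging to $\sigma_0$ sweeps out a non-zero class $h_j\in H_3(T^2\times\Pi)$ in $G_j$. This group has a basis consisting of two of the three boundary tori. A dual basis is given by loops that leave the hub along one leg of $G_j$ and return along another. So there are loops $\ell_1,\dots,\ell_k$ in $Z_m$ with $\ell_j\cdot h_j\neq0$ and $\ell_l\cdot h_j=0$ for $l\neq j$.

The lifts of $\sigma$ other than $\sigma_0$ lie in balls, so they are null-homologous in $Z_m$. Lemma~\ref{L:drag}(b) therefore gives, for every $c\in\cK$,
\begin{equation}\label{E:flux}
c\cdot\wt\beta_j(\ell_l)=\pm(\ell_l\cdot h_j)(c\cdot\sigma_0)=\pm2\,(\ell_l\cdot h_j).
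\end{equation}

Each $\wt\beta_j(t)$ is the identity on $\nu(\sigma_0)$. By Lemma~\ref{L:vanish} there is a single $p$ such that the loops $\wt\beta_j(t)^{-1}\cdot p$, for $j\leq k$, are null-homotopic in $\cP_c^\emptyset$ for every $c\in\cK$. Since $b^+(Z_m)>k+2$, this $p$ and the loops $\ell_j$ define a homomorphism
\[
\Psi\colon\cE_k(M)\to\bigoplus_{c\in\cK}\Z,\qquad\Psi(a)=\bigl(\sw(\wt a,c)\bigr)_{c\in\cK}.
\]

The diffeomorphism $\wt\alpha_i$ is the product of $\alpha_i$, acting on $A\subset Z_m$, and a diffeomorphism supported in the small balls. The latter is the identity on $\nu(\sigma_0)$, so its invariants vanish on $\cK$ by Lemma~\ref{L:vanish}. (Recall that in degree zero they do not depend on $p$.) Hence $\sw(\wt\alpha_i,c)=\sw(\alpha_i,c)$. By~\eqref{E:flux} we may apply Proposition~\ref{P:comm} $k$ times, and we find
\[
\sw(\wt a_{k,i},c)=\pm\,2^k\prod_{j=1}^k(\ell_j\cdot h_j)\cdot\sw(\alpha_i,c)\qquad\text{for all }c\in\cK .
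\]

After division by the common non-zero factor, the vectors $\Psi(a_{k,i})$ are linearly independent modulo $2$ by Proposition~\ref{P:base}. So they are linearly independent over $\Z$. The image of $\Psi$ is thus a subgroup of infinite rank in a countable free abelian group, and is isomorphic to $\Z^\infty$.\hfill\qedsymbol

\begin{remark}
For $k\geq1$ the $M$-bundles over $S^{k+1}$ obtained by clutching with the $a_{k,i}$ are Whitehead products in $B\diff_\partial(M)$. Every characteristic class of $M$-bundles with untwisted coefficients therefore vanishes on them, although they are independent as smooth bundles relative to the boundary.
\end{remark}

The argument needs $\sigma$ to be homologically essential in $M$, so the manifold $Y$ of Theorem~\ref{T:A} has positive first Betti number. This leaves the following question.

\begin{question}
Does the conclusion of Theorem~\ref{T:A} hold for some integer homology sphere?
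\end{question}

\section{Families of submanifolds}\label{S:sub}

Let $\sub(Y,X)=\emb(Y,X)/\diff(Y)$ be the space of submanifolds of $X$ diffeomorphic to $Y$, and let $\sub^{\Top}(Y,X)$ be its locally flat counterpart. In general, a non-trivial family of embeddings could become trivial after reparameterization. As in~\cite{AR1}, hyperbolicity controls this.

\begin{corollary}
For $Y\subset\R^4\subset X$ as in Theorem~\ref{T:A} and every $k\geq1$, the group
\[
\ker\left[\pi_k(\sub(Y,X))\to\pi_k(\sub^{\Top}(Y,X))\right]
\]
maps onto $\Z^\infty$.
\end{corollary}

\begin{proof}
By Gabai~\cite{gabai} and Hatcher~\cite{hatcher}, both $\diff(Y)$ and $\homeo(Y)$ are weakly equivalent to the finite group $\mathrm{Isom}(Y)$. So in either category, passing from embeddings to submanifolds induces an isomorphism on $\pi_k$ for $k\geq2$. On $\pi_1$ it induces an injection, whose image is the kernel of the monodromy homomorphism to $\mathrm{Isom}(Y)$. A topologically trivial loop of submanifolds has trivial monodromy. Hence for every $k\geq1$ the kernel in the statement is isomorphic to the kernel in Theorem~\ref{T:A}.
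\end{proof}

\end{document}
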